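# Essential skeleta of hyperkähler degenerations beyond Hilbert schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kontsevich–Soibelman picture predicts that the essential skeleton of a maximal degeneration of hyperkähler manifolds of dimension $2n$ is $\mathbb{CP}^n$. We prove this, up to PL homeomorphism, for all degenerations of $K3^{[n]}$ type with $n-1$ squarefree, of $\mathrm{Kum}_n$ type with $n+1$ squarefree, and of OG6 type. For the other values of $n$ we prove it at cusps of divisibility one. In type II the skeleton is an $n$-simplex. The proof rests on two general theorems about multi-parameter Calabi–Yau degenerations.

## 1. Introduction

We work over $\mathbb C$. Let $(C,0)$ be a smooth pointed algebraic curve, and consider a smooth projective family of hyperkähler manifolds of dimension $2n\ge4$ over $C\setminus 0$. After a finite base change it has a minimal dlt model with reduced special fibre. The dual complex of that fibre is the *essential skeleton* $\mathrm{Sk}$.

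We may assume that the monodromy on $\Lambda=H^2(X_t,\mathbb Z)$ is unipotent, with logarithm $N$. The degeneration has type I if $N=0$, type II if $N\neq0=N^2$, and type III if $N^2\ne0$. In type III one expects $\mathrm{Sk}\cong\mathbb{CP}^n$ [KS, KLSV, BM].

### Previous results

* Kollár, Laza, Saccà and Voisin [KLSV] proved that $\dim\mathrm{Sk}=0,n,2n$ in types I, II, III. In type III they showed that $\mathrm{Sk}$ is a simply connected pseudomanifold with the rational cohomology of $\mathbb{CP}^n$.
* Brown and Mazzon [BM] proved that $\mathrm{Sk}$ is a point, a simplex or $\mathbb{CP}^n$ when the family is the Hilbert scheme of a degenerating K3 surface, or the generalised Kummer variety of a degenerating abelian surface. Explicit models for such families are constructed in [GHHZ, ST, HHZ, KH].
* Tosatti–Zhang [TZ] and Engel–Mauri [EM] study metric limits and special Lagrangian fibrations. They do not identify the base with the whole skeleton.

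The families in [BM] have Picard rank at least two, so they lie in Noether–Lefschetz divisors. To my knowledge, the homeomorphism type was unknown for a general degeneration of any deformation type.

### New results

The *divisibility* of $x\in\Lambda$ is the positive generator of $(x,\Lambda)$, for the Beauville–Bogomolov form. The symbol $\cong$ between polyhedra means PL homeomorphism.

**Theorem 1.** *Consider a degeneration of $K3^{[n]}$, $\mathrm{Kum}_n$ or OG6 type such that*

$(*)$ *every primitive isotropic vector of $\Lambda\cap\operatorname{im}N$ has divisibility one.*

*Then $\mathrm{Sk}\cong\Delta^n$ in type II, and $\mathrm{Sk}\cong\mathbb{CP}^n$ in type III.*

*Condition $(*)$ always holds for $K3^{[n]}$ type with $n-1$ squarefree, for $\mathrm{Kum}_n$ type with $n+1$ squarefree, and for OG6 type.*

This settles the conjecture for all known hyperkähler fourfolds, including Fano varieties of lines on cubic fourfolds, double EPW sextics and Debarre–Voisin varieties. It also covers EPW cubes and Lehn–Lehn–Sorger–van Straten eightfolds. I do not treat OG10, unknown deformation types, or degenerations violating $(*)$.

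The two general results are the following. Theorem 2 (§3) says that the skeleton of a Calabi–Yau degeneration is constant along a boundary divisor, including at its special points. Theorem 3 (§4) says that specialising from a cone of maximal degenerations to a maximally degenerate face induces a map of skeleta with collapsible fibres.

Carocci and Nabijou [CN] control a degeneration through its whole cone $\tau$ of tropical parameters and the linear *position maps* on $\tau$ that locate its vertices. They use these maps to describe rubber torus actions on expansions. We use their language of position maps in §2 and §4 for Calabi–Yau families, where $\tau$ is a cone of directions in moduli.

## 2. Skeleta over a cone

### Standard facts

By a *degeneration* we mean a projective morphism to a smooth pointed curve whose geometric generic fibre is birational to a projective variety with canonical singularities and trivial canonical sheaf.

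After base change, take a semistable model $f:Y\to C$ and a local generator $\omega$ of $f_*\omega_{Y/C}$. Then $\mathrm{Sk}$ is the subcomplex of the dual complex $\mathcal D(Y_0)$ formed by the strata not contained in the zero divisor of $\omega$. We use the following facts.

**(S1)** $\mathrm{Sk}$ is a birational invariant and is unchanged by further base change. It is the dual complex of any minimal dlt model with reduced special fibre [MN, NX, dFKX].

**(S2)** $\mathrm{Sk}$ is pure-dimensional. The same holds for the dual complex of the coefficient-one part of a crepant log resolution of an lc model $(X,X_0)$ with $K_X+X_0\sim0$ [Ko, 4.40], [dFKX, Prop. 11].

**(S3)** If a finite group acts birationally, preserving the volume form, then the skeleton of the quotient is the quotient of the skeleton [BM, §6].

**(S4)** Let $Y$ be a smooth variety, proper over a curve with local parameter $t$. Let $\eta=\omega\wedge dt/t$ be a rational top form such that $\operatorname{div}\eta$ and $\operatorname{div}t$ together have snc support. Suppose its polar divisor is nonempty, reduced and contained in $Y_0$. Let $m+1$ be the largest codimension of a stratum of the polar divisor. Then
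$$\lim_{t\to0}\ |\log|t||^{-m}\int_{Y_t}|\omega|^2=\sum_W a_W\int_W|\operatorname{Res}_W\eta|^2,$$
where $W$ runs over the polar strata of codimension $m+1$. Every term is positive. If the polar components through $W$ have multiplicity one in $Y_0$, then $a_W$ is a universal constant $\kappa_m$, and $\kappa_0=1$ [BJ, Thm. A and §8].

### The tropical family

A *Calabi–Yau family* over a smooth variety $S$ is a projective morphism from a variety to $S$ which is smooth over a dense open set $S^\circ$, with connected $d$-dimensional fibres with trivial canonical bundle. An *arc* is a morphism $\gamma:(C,0)\to S$, and its *centre* is $\gamma(0)$. If $\gamma$ meets $S^\circ$, let $\mathrm{Sk}(\gamma)$ be the skeleton of the pulled-back family.

Suppose $f:\mathcal Y\to S$ is a projective birational model of the family that is semistable near $o\in S$. Thus the boundary of $S$ is $t_1\cdots t_r=0$, its pullback is a reduced snc divisor on the smooth variety $\mathcal Y$, and $f$ is locally given by $t_j=\prod_{i\in I_j}x_i$, with the $I_j$ disjoint, times a smooth morphism. Let $\omega$ generate the line bundle $(f_*\omega_{\mathcal Y/S})^{\vee\vee}$ near $o$, and let $G$ be its zero divisor. Call a stratum *essential* if it is not contained in $G$.

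An essential stratum of $\mathcal Y_o$ gives a cone with a linear map
$$\mathbb R_{\ge0}^{I_1\sqcup\dots\sqcup I_r}\longrightarrow\tau=\mathbb R_{\ge0}^r,$$
which sums the coordinates in each $I_j$. As in [CN, §1], the fibres form a family of polyhedral complexes. Over an interior point $w\in\tau$ the cells are $\prod_j w_j\Delta^{I_j}$, and the vertex $v=(i_1,\dots,i_r)$ has the linear position map
$$\varphi_v(w)=\sum_j w_je_{i_j}.$$
All these fibres are therefore PL homeomorphic to one complex $P_o$, with cells $\prod_j\Delta^{I_j}$.

**Lemma 2.1.** *Suppose $P_o\neq\emptyset$. Let $\gamma$ be an arc centred at $o$, not contained in the boundary, over whose generic point $f$ is smooth and birational to the given smooth family. Then $\mathrm{Sk}(\gamma)\cong P_o$.*

*Proof.* Put $w_j=\operatorname{ord}_\gamma t_j$, and let $u$ be a local parameter on $C$. The pullback of $\mathcal Y$ has local equations $\prod_{i\in I_j}x_i=(\text{unit})\,u^{w_j}$. It is log smooth over $C$ with special fibre $\mathcal Y_o$, and $\omega$ is a section of its relative log canonical bundle vanishing exactly along $G$.

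Toroidal semistable reduction [KKMS] is log étale and subdivides the cells $\prod w_j\Delta^{I_j}$. Each new stratum maps onto the old stratum whose open cell contains its open cell. So the new essential strata subdivide $P_o$. ∎

Let $D\subset S$ be a prime divisor. Apply semistable reduction over its generic point, and then Lemma 2.1 with $r=1$. We obtain a polyhedron $\mathrm{Sk}_D$ and a dense open set $D^\circ\subset D$ such that $\mathrm{Sk}(\gamma)\cong\mathrm{Sk}_D$ for every arc centred in $D^\circ$ and meeting $S^\circ\setminus D$.

## 3. Constancy along a boundary divisor

Call a Calabi–Yau family *birationally smooth* over an open subset of $S$ if, analytically locally on that subset, it is bimeromorphic to a smooth proper family of Kähler manifolds with trivial canonical bundle. We require the bimeromorphic map to be an isomorphism over $S^\circ$. We call these smooth families *local models*.

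**Theorem 2.** *Let $D\subset S$ be a smooth prime divisor, and let a Calabi–Yau family be birationally smooth over $S\setminus D$. Let $\gamma$ be any arc with $\gamma^{-1}(D)=\{0\}$.*

*After a finite base change of $C$, there is a degeneration with skeleton $\mathrm{Sk}_D$ whose general fibres are bimeromorphic to the fibres of the local models along $\gamma$. If $\gamma$ meets $S^\circ$, this degeneration is birational to the pullback, so $\mathrm{Sk}(\gamma)\cong\mathrm{Sk}_D$.*

For K3 surfaces, compare the families of Kulikov models in [FS, AE].

*Proof.* **Step 1: reduction to a surface.** Choose étale coordinates $(x,z)$ at $\gamma(0)$ with $D=\{x=0\}$. For a general vector $b$, consider
$$C\times\mathbb A^1\to\mathbb A^{\dim S},\qquad (c,s)\mapsto\big(x(\gamma(c)),\,z(\gamma(c))+sb\big).$$
Étale locally this lifts to $S$, extending $\gamma$. Its image meets $S^\circ$, and the image of $\{0\}\times\mathbb A^1$ meets $D^\circ$.

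We may therefore assume that $S$ is a surface with coordinates $t,s$ at $o=\gamma(0)$, that $D=\{t=0\}$, and that $C=\{s=0\}$. After extracting a root of $t$, the monodromy around $D$ is unipotent and there is a semistable model over the generic point of $D$. We shrink $S$ around $o$ freely.

**Step 2: the Hodge norm.** The local models show that the polarised variation of Hodge structure on primitive $H^d$ extends to $S\setminus D$. Its piece $F^d$ is the bundle of volume forms of the local models. Let $\omega$ be an algebraic local generator of the canonical extension of $F^d$ to $S$. We claim that near $o$
$$\|\omega\|^2:=\int_{\text{fibre}}|\omega|^2=c(t,s)\,|\log|t||^m,\tag{1}$$
with $c$ continuous and positive.

By the nilpotent orbit theorem [Sch], $\omega=\exp\big(\frac{\log t}{2\pi i}N\big)\psi(t,s)$ with $\psi$ holomorphic. Here $N$ is the monodromy logarithm on $H^d$. So $\|\omega\|^2$ is a polynomial in $|\log|t||$, whose $k$-th coefficient is a nonzero constant times $Q(N^k\psi,\bar\psi)$, with $Q$ the polarisation.

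Let $m$ be maximal with $N^m\psi(0,s)\neq0$. It is independent of $s$, because the limit Hodge numbers are constant along $D$. The $m$-th coefficient is nonzero on $D$, because the limit mixed Hodge structure is polarised. The higher coefficients are $O(|t|)$. This proves (1).

Put $\Omega=\omega\wedge ds\wedge dt/t$. By (1) and Fubini's theorem, $|t|^{2\epsilon}|\Omega|^2$ and $|ts|^{2\epsilon}|\Omega/s|^2$ are integrable over compact subsets of $S$ for every $\epsilon>0$. Hence on every smooth model:

* $\Omega$ has at most simple poles, all lying over $D$;
* $\Omega/s$ has at most simple poles.

**Step 3: a minimal model over $S$.** Choose a smooth projective model $\mathcal Y\to S$ with the given generic fibre, semistable over the generic point of $D$, on which $\operatorname{div}t$ has snc support. The divisor
$$G=\operatorname{div}\Omega+(\operatorname{div}t)_{\rm red}$$
is effective and vertical.

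Every prime divisor of $S$ is dominated by a prime divisor of $\mathcal Y$ not contained in $G$. For $D$ this follows from (1), since otherwise $\|\omega\|$ would tend to zero along $D$. For any other prime divisor, its preimage $E$ in a local model has $\operatorname{ord}_E\Omega=0$. A holomorphic top form on a manifold vanishes along every exceptional divisor over it. So $E$ appears on $\mathcal Y$, and it is not in $G$.

Thus $G$ is very exceptional over $S$. By [Bi, Thm. 3.4], a minimal model program for $(\mathcal Y,(\operatorname{div}t)_{\rm red})$ over $S$ contracts $G$. We obtain a $\mathbb Q$-factorial dlt pair $(\mathcal X,B)$ with
$$B=(\operatorname{div}t)_{\rm red}=-\operatorname{div}\Omega.$$

Let $X=\operatorname{div}s$ on $\mathcal X$. By Step 2, $(\mathcal X,B+X)$ is lc. So $X$ is reduced and contains no stratum of $B$. After shrinking $S$, every stratum of $B$ therefore dominates $D$. In particular $B=\operatorname{div}t$.

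On a local model over $S\setminus D$, the form $\Omega/s$ has no zeros and has one smooth polar divisor, the family over $C$. So $X$ is prime and bimeromorphic to that family, and it is the only lc centre of $(\mathcal X,X)$ not contained in $B$. No lc centre of $(\mathcal X,X)$ lies in the Cartier divisor $B$, because $(\mathcal X,B+X)$ is lc. Hence $(\mathcal X,X)$ is plt.

By adjunction, $X$ is normal with canonical singularities. With $X_0=B|_X$, the pair $(X,X_0)$ is lc and $K_X+X_0\sim0$.

**Step 4: transversality.** Let $Z$ be a stratum of $B$ of codimension $k$. We claim that $(\mathcal X,B+X)$ is snc at each generic point of $Z\cap X$.

Such a point has codimension $k+1$ and lies on $k+1$ $\mathbb Q$-Cartier components of the reduced boundary of an lc pair. By [K+, 18.22] (see also [dFKX, §5]), the pair is locally a quotient of $\mathbb A^{k+1}$, with its coordinate hyperplanes, by a finite diagonal group without reflections.

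Since $X$ is Cartier, the corresponding coordinate is invariant. So the group fixes the axis lying over $Z$. But $\mathcal X$ is smooth at the generic point of $Z$, so the group is trivial. This proves the claim.

**Step 5: the strata of $B$ account for all the volume.** For small $s\ne0$, the slice of $\mathcal X$ at $s$ is a minimal dlt model near $t=0$, with reduced special fibre and dual complex $\mathrm{Sk}_D$. By (1) and (S4), the largest codimension of a stratum of $B$ is $m+1$, and
$$c(0,s)=\kappa_m\sum_{\operatorname{codim}Z=m+1}\ \int_{Z_s}|\omega_Z|^2,\qquad\text{where }\operatorname{Res}_Z\Omega=\omega_Z\wedge ds.\tag{2}$$

Fix such a $Z$. It is a minimal stratum, so adjunction gives a klt pair on $Z$. Its boundary is the integral divisor $-\operatorname{div}\operatorname{Res}_Z\Omega$, and hence is zero. Adjunction also shows that $(Z,X|_Z)$ is lc.

Apply (S4) to $\omega_Z\wedge ds/s$ on a log resolution of $Z$. The integrals in (2) stay bounded as $s\to0$, so the polar components are pairwise disjoint. By the connectedness theorem [KM, 5.48], the polar locus is connected over each point of $Z$. It therefore consists only of the strict transform of $Z\cap X$. Now (S4) with exponent zero computes the limit of (2):
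$$c(0,0)=\kappa_m\sum_{W\in\mathcal W}\int_W|\operatorname{Res}_W(\Omega/s)|^2.\tag{3}$$
Here $\mathcal W$ is the set of components of the intersections $Z\cap X$ with $\operatorname{codim}Z=m+1$.

We can also compute $c(0,0)$ by applying (S4) to a log resolution of $(X,X_0)$ that is an isomorphism over the snc locus. By (1), the exponent is again $m$. By Step 4, each $W\in\mathcal W$ is a deepest polar stratum and contributes exactly its term in (3). Every contribution is positive. Hence there are no other deepest polar strata.

**Step 6: conclusion.** By Step 5 and (S2), every lc centre of $(X,X_0)$ contains some $W\in\mathcal W$. By Step 4, $(X,X_0)$ is therefore dlt, and its strata are exactly the irreducible components of the intersections $Z\cap X$, for $Z$ a stratum of $B$.

Two components of one such intersection cannot meet. Their intersection would be a union of lc centres, so it would contain some $W\in\mathcal W$. But $Z\cap X$ is smooth at the generic point of $W$.

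Also, $Z\cap X$ is generically reduced, so the Stein factorisation of $Z\to D$ is unramified over $o$. Thus the sets $\pi_0(Z_s)$ are constant for small $s$, including $s=0$, compatibly with inclusions of strata. It follows that $\mathcal D(X_0)\cong\mathrm{Sk}_D$. By (S1), $X\to C$ is the required degeneration. ∎

## 4. Specialising to a face of the cone

**Theorem 3.** *Consider a Calabi–Yau family of relative dimension $d$ over $S$. Let $D_1,D_2$ be smooth prime divisors meeting transversally at $o$, and suppose $\dim\mathrm{Sk}_{D_1}=d$.*

*For every sufficiently small rational $\epsilon>0$ there is an arc $\gamma$ centred at $o$, meeting $S^\circ$, with $\operatorname{ord}_\gamma D_2/\operatorname{ord}_\gamma D_1=\epsilon$, and a PL surjection*
$$\mathrm{Sk}(\gamma)\to\mathrm{Sk}_{D_1}$$
*with collapsible fibres. If $\mathrm{Sk}(\gamma)$ is a closed PL manifold, then $\mathrm{Sk}(\gamma)\cong\mathrm{Sk}_{D_1}$.*

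The fibres will be dual complexes of degenerations of log Calabi–Yau pairs. De Fernex, Kollár and Xu proved contractibility for degenerations of rationally connected varieties [dFKX, Thm. 4]. We follow their method, and use the Calabi–Yau structure to obtain collapsibility.

Call a normal projective variety $Y$ *maximal* if it carries a generalised lc pair $(Y,B+M)$, with $K_Y+B+M\sim_{\mathbb Q}0$, having a quasi-monomial lc place of rational rank $\dim Y$. A dlt log Calabi–Yau pair with a zero-dimensional stratum gives an example.

**Lemma 4.1.** *Let $Y$ be maximal.*

1. *The target of a birational contraction from $Y$ is maximal.*
2. *If $Y\to Y'$ is a surjection with connected fibres onto a normal projective variety, then $Y'$ is maximal.*
3. *If $Y$ is klt of positive dimension, then $K_Y$ is not pseudo-effective.*

*Proof.* (1) The pushforward of the generalised pair is crepant to it.

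(2) The canonical bundle formula [Fi, Thm. 1.4] gives a generalised lc Calabi–Yau pair on $Y'$. By the definition of the discriminant, a divisorial lc place restricts to an lc place or to the trivial valuation. By continuity the same holds for quasi-monomial lc places. By Abhyankar's inequality, a valuation of rational rank $\dim Y$ restricts to one of rational rank $\dim Y'$.

(3) Suppose $K_Y$ is pseudo-effective. Then $K_Y$, $B$ and $M$ have nonnegative degree with respect to an ample class, so all three degrees vanish. Hence $B=0$, $K_Y\equiv0$ and $M\equiv0$. By the negativity lemma, the nef part is the pullback of $M$. So the generalised discrepancies are those of the klt variety $Y$, a contradiction. ∎

A $\mathbb Q$-factorial lc pair $(Z,E)$ with $E$ reduced is *qdlt* if every lc centre is a stratum of $E$ [dFKX, §5].

**Lemma 4.2.** *Let $Z\to C$ be projective with connected fibres, and put $E=(Z_0)_{\rm red}$. Suppose that $(Z,E)$ is $\mathbb Q$-factorial and qdlt, and that the general fibre is maximal. Then $\mathcal D(E)$ is collapsible.*

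*Proof.* We use induction on the relative dimension. In relative dimension zero the complex is a point.

Otherwise $K_Z+E$ is not pseudo-effective over $C$, by Lemma 4.1(3). The pair $(Z,E-\epsilon Z_0)$ is klt for small $\epsilon>0$. So a $(K_Z+E)$-MMP over $C$ ends with a Mori fibre space [BCHM, 1.3.3].

The divisor $E$ is the support of an effective divisor that is numerically trivial over $C$. Therefore $\mathcal D(E)$ collapses onto the dual complex of the output, by [dFKX, Thm. 19 and Cor. 22], which also hold for qdlt pairs. By Lemma 4.1(1), we may assume that $Z$ itself has a Mori fibre structure $g:Z\to Z'$ over $C$.

Put $E'=(Z'_0)_{\rm red}$. We recall from [dFKX, §5] why $(Z',E')$ is qdlt with the same dual complex. Since $\rho(Z/Z')=1$, the variety $Z'$ is $\mathbb Q$-factorial, and the components of $E$ are the preimages of those of $E'$. As $g$ has connected fibres, the connected components of their intersections correspond bijectively.

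Add a general ample $\mathbb Q$-divisor to $E$ to make the log canonical class $g$-trivial. The canonical bundle formula gives a generalised lc pair on $Z'$ with boundary at least $E'$, whose lc centres are images of strata of $E$. Dropping the extra boundary and the nef part does not lower discrepancies. So $(Z',E')$ is qdlt, and $\mathcal D(E')=\mathcal D(E)$.

The general fibre of $Z'\to C$ is maximal by Lemma 4.1(2), so induction applies. ∎

*Proof of Theorem 3.* Cutting by general hypersurfaces through $o$, we may assume that $S$ is a surface. By semistable reduction [AK, ALT], there are an alteration $S'\to S$ and a projective semistable model $\mathcal Y\to S'$. We may arrange that the boundary of $S'$ contains the preimage of $D_1\cup D_2$.

Choose a boundary curve $D'$ dominating $D_1$ and a point $o'\in D'$ above $o$. The preimage of $D_2$ passes through $o'$ and does not contain $D'$, so $o'$ is a node of the boundary. Take boundary coordinates $t,s$ there, with $D'=\{t=0\}$. Up to units, the equations of $D_1$ and $D_2$ pull back to $t^ps^q$ and $s^r$, with $p,r>0$.

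The arcs $(t,s)=(u^\alpha,cu^\beta)$, with $c$ general, have ratio of contact orders $r\beta/(p\alpha+q\beta)$. This takes every sufficiently small positive rational value.

The strata of $\operatorname{div}t$ have reduced fibres over $D'$. After passing to an étale neighbourhood of $o'$, we may assume that these fibres are connected.

Let $\omega$ and $G$ be as in §2, and put $P=P_{o'}$. Let $P'$ be the complex of essential strata of $\operatorname{div}t$. By Lemma 2.1 at a general point of $D'$, we have $P'\cong\mathrm{Sk}_{D_1}$. Letting $w\in\tau=\mathbb R^2_{\ge0}$ tend to $(1,0)$ in the position maps defines a PL map
$$\pi:P\to P'.$$
On each cell it is the projection $\Delta^{I_1}\times\Delta^{I_2}\to\Delta^{I_1}$. We now identify its fibres.

The generic fibre has a good minimal model. So a $K_{\mathcal Y}$-MMP with scaling over $S'$ ends with a good minimal model $\mathcal X$ [HX, 2.9 and 2.12]. The transform of $G$ is relatively semiample, and it vanishes on the generic fibre, which has Kodaira dimension zero. Since $\mathcal Y\to S'$ is flat, each of its components dominates a curve.

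By Zariski's lemma, over the generic point of such a curve the transform of $G$ is a multiple of the fibre, which is reduced. This multiple is zero, because $\omega$ is a generator and the MMP preserves canonical sections. Thus $G$ is contracted and $K_{\mathcal X}\sim0$.

This MMP is also one for the snc pair $(\mathcal Y,\operatorname{div}ts)$, so $(\mathcal X,\operatorname{div}ts)$ is dlt. The MMP is an isomorphism outside $G$. It is also an isomorphism at the generic point of every lc centre of the output [dFKX, Lemma 16]. Hence the strata of $\operatorname{div}ts$ on $\mathcal X$ are exactly the transforms of the essential strata. In particular $P\ne\emptyset$, and $P\cong\mathrm{Sk}(\gamma)$ for the arcs above, by Lemma 2.1.

Let $Z\subset\mathcal X$ be the stratum corresponding to a cell of $P'$. The fibre of $\pi$ over an interior point of that cell is $\mathcal D(Z_0)$, where $Z_0$ is the fibre of $Z\to D'$ over $o'$.

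By adjunction, the general fibre of $Z\to D'$ underlies a dlt log Calabi–Yau pair. This pair has a zero-dimensional stratum, since $P'$ is pure of dimension $d$. Take a small $\mathbb Q$-factorialisation of $Z$, which does not change the dual complex, and drop the horizontal boundary. Lemma 4.2 shows that $\mathcal D(Z_0)$ is collapsible.

The last assertion follows from Cohen's theorem [Co, Thm. 11.1]: if a PL map from a closed PL manifold onto a polyhedron has collapsible point inverses, then its source and target are PL homeomorphic. ∎

## 5. Standard examples

We call the following varieties *standard*:

* the Hilbert scheme $\Sigma^{[n]}$ of a projective K3 surface $\Sigma$;
* the generalised Kummer variety $K_n(A)$ of an abelian surface $A$;
* O'Grady's sixfold $\widetilde K(A)$, for a principally polarised abelian surface $(A,\theta)$.

The last is the symplectic resolution of an Albanese fibre of the moduli space $M_v(A)$ of sheaves with $v=(0,2\theta,2)$, for a $v$-generic polarisation.

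**Proposition 5.1.** *If the very general fibre of a degeneration is birational to a standard variety of dimension $2n$, then its skeleton is a point, $\Delta^n$ or $\mathbb{CP}^n$.*

*Proof.* The geometric generic fibre is isomorphic, as an abstract scheme, to a very general fibre. So after a finite base change the degeneration is birational to the standard construction applied to a degenerating surface.

In the first two cases the result is [BM]. In particular,
$$\mathrm{Sk}(\Sigma^{[n]})\cong\operatorname{Sym}^n\mathrm{Sk}(\Sigma).$$
The identifications with $\mathbb{CP}^n$ come from linear systems on $\mathbb P^1$ or on an elliptic curve. They can be chosen subanalytic, so the PL structure is the standard one [SY].

For $\widetilde K(A)$ we use the double cover of Rapagnetta and Mongardi–Rapagnetta–Saccà [MRS]. Let $\Sigma$ be the Kummer K3 surface of $A$, with exceptional curves $E_p$ for $p\in A[2]$. A general curve in $|2\theta|\simeq\mathbb P^3$ is an étale double cover of a smooth genus three curve $Q\subset\Sigma$ disjoint from the $E_p$. The cover is defined by $\eta=\mathcal O(\frac12\sum_pE_p)|_Q$.

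Let $Y$ be the relative $\operatorname{Pic}^3$ of these curves $Q$. It is birational to $\Sigma^{[3]}$. Pullback of line bundles maps $Y$ to $M_v(A)$, and its fibres are the orbits of the involution $\iota=(-)\otimes\eta$. The image lies in an Albanese fibre, because $\Sigma^{[3]}$ is simply connected. Comparing dimensions, $\widetilde K(A)$ is birational to $Y/\iota$. By (S3), it suffices to show that $\iota$ acts trivially on $\mathrm{Sk}(Y)$.

If $A$ has potentially good reduction, this skeleton is a point. Otherwise, after base change, the torus in the Raynaud uniformisation of $A$ contains a point $a$ of order two. Tropicalisation identifies $\mathrm{Sk}(A)$ with a real torus, on which translations act through their tropical positions [BM, §6]. A root of unity has tropical position zero. So translation by $a$ acts trivially on $\mathrm{Sk}(A)$. The induced map $g$ then acts trivially on $\mathrm{Sk}(\Sigma)$ and on $\mathrm{Sk}(Y)=\operatorname{Sym}^3\mathrm{Sk}(\Sigma)$.

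Choose an affine hyperplane $\Pi\subset A[2]$ whose complement is $\Pi+a$. The class $L_\Pi=\frac12\sum_{p\in\Pi}E_p$ belongs to the Kummer lattice, so it is integral. Tensoring by $L_\Pi|_Q$ defines a birational involution $\nu$ of $Y$. Its conjugate $g\nu g^{-1}$ is tensoring by $L_{\Pi+a}|_Q$. Therefore
$$\iota=\nu\, g\,\nu\, g^{-1}.$$
On $\mathrm{Sk}(Y)$ this acts as $\nu^2=1$. ∎

## 6. Proof of Theorem 1

### Condition $(*)$

Let $U$ denote the hyperbolic plane. For $K3^{[n]}$ and $\mathrm{Kum}_n$ types, $\Lambda=L\oplus\mathbb Ze$, where $L$ is even unimodular and contains $U^3$. Here $e^2=-2k$, with $k=n-1$ and $k=n+1$ respectively.

A primitive vector of divisibility $r$ has the form $rx+be$, with $x\in L$ and $\gcd(r,b)=1$. If it is isotropic, then $r^2x^2=2kb^2$, so $r^2\mid k$.

For OG6 type, $\Lambda=U^3\oplus\langle-2\rangle^2$. An isotropic vector of divisibility two has the form $2x+b_1e_1+b_2e_2$, with $b_1^2+b_2^2=2x^2\equiv0\pmod 4$. Both $b_i$ are even, so the vector is not primitive.

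This proves the last assertion of Theorem 1.

### A family over the period space

Mark one fibre of the given degeneration, and let $h\in\Lambda$ be its polarisation. Let $\mathfrak M$ be its connected component in the moduli space of marked manifolds. Let $\mathbb D$ be the corresponding component of the period domain of $h^\perp$.

We use surjectivity of the period map (Huybrechts) and the global Torelli theorem (Verbitsky), in the form given in [Ma1, Thms. 2.2 and 5.16]. Every period is attained in $\mathfrak M$. The members of $\mathfrak M$ with a given period are bimeromorphic, and correspond to the Kähler-type chambers of the positive cone.

**Lemma 6.1.** *There are a neat arithmetic group $\Gamma$ and a birationally smooth Calabi–Yau family over $\Gamma\backslash\mathbb D$ with the following properties. The fibres of its local models are members of $\mathfrak M$ with the corresponding periods. After a finite base change, the given family over $C\setminus0$ is pulled back from its smooth part.*

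*Proof.* Automorphisms of manifolds of our three types act faithfully on total rational cohomology (Beauville, Oguiso, Mongardi–Wandel; see [JL]). So polarised manifolds with a level-3 structure on total cohomology modulo torsion have a smooth quasi-projective fine moduli space [Vi]. Let $M$ be the relevant component. After a finite base change, the given family is pulled back from $M$.

Let $\Gamma_0$ be the neat group of isometries of $\Lambda$ that fix $h$, preserve $\mathbb D$ and are trivial modulo 3. The period map $M\to\Gamma_0\backslash\mathbb D$ is algebraic and étale. Let $\overline M\supset M$ be the normalisation of $\Gamma_0\backslash\mathbb D$ in $M$, and extend the universal family projectively over $\overline M$.

Take $y\in\overline M$, a small ball $V$ around its image $x$, and the component $V_y$ of the preimage of $V$ that contains $y$. Parallel transport of the marking lifts $V$ to $\mathbb D$, and marks the fibres over $V_y\cap M$ as members of $\mathfrak M$.

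Choose a member of $\mathfrak M$ with period $x$ on which $h$ is nef, by choosing a chamber whose closure contains $h$. After shrinking $V$, its Kuranishi family gives a smooth family over $V$. By base point freeness and vanishing, $h$ is relatively semiample and big. So this family is bimeromorphic to one that is projective over $V$. The locus $V^\circ$ where $h$ is ample is the complement of a proper analytic subset.

A fibre over $V_y\cap M$ is isomorphic to the Kuranishi fibre with the same period, because $h$ is ample on the first and nef on the second. Transporting the level structure of one such fibre gives a section $V^\circ\to V_y\cap M$ of the period map. The finite map $V_y\to V$ therefore has degree one. It is an isomorphism, and identifies $V_y\cap M$ with $V^\circ$.

Over $V^\circ$ the two polarised families are isomorphic. The isomorphism is a section of their relative Isom space, which is finite over $V^\circ$ and Zariski open in a relative Hilbert space proper over $V$. It therefore extends bimeromorphically over $V$.

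So the family is birationally smooth, and $\overline M$ is a finite étale cover $\Gamma\backslash\mathbb D$ of $\Gamma_0\backslash\mathbb D$. ∎

### Boundary divisors

In types II and III, the primitive lattice $J=\Lambda\cap\operatorname{im}N\subset h^\perp$ has a basis $\delta,\lambda$ with $\delta^2=(\delta,\lambda)=0$, such that $N$ is a positive multiple of
$$N_{\delta,\lambda}(x)=(x,\lambda)\delta-(x,\delta)\lambda.$$
Here $\lambda^2=0$ in type II and $\lambda^2>0$ in type III.

The ray through $N$ defines a smooth partial toroidal compactification of $\Gamma\backslash\mathbb D$, with one smooth irreducible boundary divisor $D_N$ [AMRT]. By the nilpotent orbit theorem, every arc whose monodromy logarithm lies on this ray is centred on $D_N$. Theorem 2 gives
$$\mathrm{Sk}\cong\mathrm{Sk}_{D_N}.\tag{4}$$

Call $N$ *split* if $\delta$ has divisibility one in $\Lambda$ and $\lambda$ has divisibility one in $\delta^\perp/\delta$.

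**Proposition 6.2.** *If $N$ is split, then $\mathrm{Sk}_{D_N}$ is $\Delta^n$ in type II and $\mathbb{CP}^n$ in type III.*

*Proof.* There is a sublattice $T\subset\Lambda$ such that every projective member of $\mathfrak M$ with period in $T\otimes\mathbb C$ is birational to a standard variety.

* For $K3^{[n]}$ and $\mathrm{Kum}_n$ types, take a parallel transport of $H^2(\Sigma,\mathbb Z)$ or $H^2(A,\mathbb Z)$. The assertion follows from surjectivity of the period map for K3 surfaces and two-dimensional tori, together with global Torelli. We may replace $T$ by its image under any monodromy operator.
* For OG6 type, take $T=\theta^\perp\simeq U^2\oplus\mathbb Z\rho$, with $\rho^2=-2$. The assertion follows from surjectivity of the period map for principally polarised abelian surfaces, the description of $H^2(\widetilde K(A))$ in [PR], and the fact that Hodge isometric OG6 manifolds are bimeromorphic [MR]. We may replace $T$ by its image under any isometry.

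We next arrange that $J\subset U^2\subset T$. Eichler's criterion [GHS, Prop. 3.3] implies that, in an even lattice containing $U^2$, vectors of divisibility one and equal square are related by a product of Eichler transvections. Apply it to move $\delta$ into the first copy of $U$ in $U^3\subset\Lambda$. Then apply it in $U^\perp\simeq\delta^\perp/\delta$ to move $\lambda$, modulo $\delta$, into the second copy.

For $K3^{[n]}$ and $\mathrm{Kum}_n$ types we take $U^3\subset T$, and transvections are monodromy operators [Ma1, Ma2]. For OG6 type, any two copies of $U^2$ are related by an isometry, because $U\oplus\langle-2\rangle^2$ is unique in its genus. So in all cases we may assume $J\subset U^2\subset T$.

We also need $T\cap h^\perp$ to be nondegenerate with exactly two positive squares. In the first two cases this holds because the projection of $h$ to $T_{\mathbb Q}$ has positive square.

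In the OG6 case, write $\Lambda=U^2\oplus\Lambda'$. The lattice $J^\perp\cap U^2$ is negative semidefinite, so the component of $h$ in $\Lambda'$ is nonzero. The group $O(\Lambda')$ acts irreducibly on $\Lambda'_{\mathbb Q}$, by Borel density. We can therefore arrange $(h,\rho)\neq0$. The projection of $h$ to $T_{\mathbb Q}$ then has negative square, and $T\cap h^\perp$ has signature $(2,2)$.

It follows that $\mathbb D_T=\mathbb D\cap\mathbb P(T\otimes\mathbb C)$ is a nonempty rational subdomain. Its image in $\Gamma\backslash\mathbb D$ is a closed algebraic subvariety. Since $J\subset T$, this image contains the punctured disc $\exp(zN)x$, for $x\in\mathbb D_T$ and $\operatorname{Im}z\gg0$. So its closure meets $D_N$.

Choose an algebraic arc in that closure, centred on $D_N$ and not contained in $D_N$. Theorem 2 gives a degeneration with skeleton $\mathrm{Sk}_{D_N}$ whose general fibres are birational to standard varieties. By Proposition 5.1, $\mathrm{Sk}_{D_N}$ is a point, $\Delta^n$ or $\mathbb{CP}^n$. Its dimension is $n$ in type II and $2n$ in type III [KLSV], which decides between these. ∎

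### End of the proof

Assume $(*)$. Then $\delta$ lies in a copy $\langle\delta,\delta'\rangle$ of $U$, with $(\delta,\delta')=1$. Hence $\bar\Lambda=\delta^\perp/\delta\simeq U^\perp$ has the same discriminant group as $\Lambda$.

**Type II.** The vector $\lambda-(\lambda,\delta')\delta$ is primitive and isotropic, and lies in $J\cap U^\perp$. By $(*)$ it has divisibility one. So $N$ is split, and we conclude by (4) and Proposition 6.2.

**Type III.** If $N$ is split, we conclude in the same way. Suppose it is not. We approximate its ray by split rays.

Let $k$ be the exponent of the discriminant group. For a prime $p\mid k$, the radical of the form on $\bar\Lambda/p\bar\Lambda$ has dimension at most two. The primitive sublattice $h^\perp\subset\bar\Lambda$ has rank at least four. By the Chinese remainder theorem, it contains a vector $\mu$ lying outside the radical modulo every $p\mid k$.

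Let $\lambda_j$ be the primitive vector on the ray through $jk\lambda+\mu$. Its divisibility divides $k$ and is prime to every $p\mid k$, so it equals one. For large $j$, the vector $\lambda_j$ lies in the same positive cone as $\lambda$. Thus the operators $N_{\delta,\lambda_j}$ are split and of type III. Their rays converge to the ray of $N$ within a fixed rational two-dimensional cone having that ray as an edge.

Choose a smooth toroidal compactification, with snc boundary, whose fan subdivides this cone [AMRT]. Let $\tau$ be the two-dimensional cone of the subdivision adjacent to $N$. Its rays give boundary divisors $D_1=\overline{D_N}$ and $D_2$. Let $o$ be a general point of the stratum corresponding to $\tau$.

We have $\dim\mathrm{Sk}_{D_1}=2n$, so Theorem 3 applies. For large $j$ it gives an arc $\gamma$, meeting $M$, whose monodromy logarithm is a positive multiple of $N_{\delta,\lambda_j}$, together with a map
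$$\mathrm{Sk}(\gamma)\to\mathrm{Sk}_{D_N}$$
with collapsible fibres. By (4) and Proposition 6.2 applied to $\gamma$, we have $\mathrm{Sk}(\gamma)\cong\mathbb{CP}^n$. This is a closed PL manifold, so Theorem 3 gives $\mathrm{Sk}_{D_N}\cong\mathbb{CP}^n$. By (4), the skeleton of the given degeneration is $\mathbb{CP}^n$. ∎
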